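# The distance to $H^\infty$ in the Bloch space, and bounded approximation in the Zygmund scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a geometric formula for the distance from a Bloch function to $H^\infty$. Call it a *halving* to cut a set into finitely many arcs and keep one half of each. The distance is comparable to the rate at which repeated halvings can change the boundary mean of the function. This describes the closure of $H^\infty$ in the Bloch space, as asked by Anderson, Clunie and Pommerenke. The same quantities compute the $K$-functional of $(L^\infty,\dot B^0_{\infty,\infty})$ on $\mathbb R^n$, and hence that of the Lipschitz and Zygmund classes on the line. We also show that bounded harmonic approximants can be made analytic, and we determine the cost of doing so up to a logarithm.

## 1. Introduction

For a complex harmonic function $H$ in the unit disc $\mathbb D$, put
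$$\|H\|_{\mathcal B}=\sup_{z\in\mathbb D}\,(1-|z|^2)\big(|\partial H(z)|+|\bar\partial H(z)|\big).$$
The Bloch space $\mathcal B$ consists of the analytic $f$ with $\|f\|_{\mathcal B}<\infty$. In 1974 Anderson, Clunie and Pommerenke [ACP] asked for a description of the closure of $H^\infty$ in $\mathcal B$. The real-variable counterpart is to describe the closure of the Lipschitz functions in the Zygmund class.

### Previous results

Jones showed that $\operatorname{dist}_{\mathcal B}(f,\mathrm{BMOA})$ is comparable to the infimum of the $\varepsilon$ for which $dA/(1-|z|)$, restricted to $\{(1-|z|^2)|f'|>\varepsilon\}$, is a Carleson measure (see [GZ]). The closure of $H^p\cap\mathcal B$ for $p<\infty$ was found in [MN] and [GMP]. Nicolau and Soler i Gibert [NS] proved the analogue of Jones's theorem for the Zygmund class on $\mathbb R$. Saksman and Soler i Gibert [SS] computed the distance to $\mathrm J_s(\mathbf{bmo})$ in $\Lambda_s(\mathbb R^n)$, and [DSYYZ] treats many further subspaces.

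These criteria measure the size of a derivative or of a difference. Size alone cannot describe the closure of $H^\infty$. The derivatives of $(1-z)^i$ and $\log(1-z)$ have comparable moduli, yet the first function is bounded and the second is not in the closure.

A necessary condition that does see cancellation is that, for every $\varepsilon>0$,
$$|f(z)-f(w)|\le C(\varepsilon)+\varepsilon\rho(z,w),\qquad z,w\in\mathbb D,\tag{1}$$
where $\rho$ is the hyperbolic distance. Limani and Nicolau [LN] showed that (1) is not sufficient.

A December 2026 preprint [P] takes up the question of [ACP] and a Zygmund analogue. Only the opening of its introduction was available to me, so I cannot compare its results with those below, and I do not claim to give the first description of the closure. Nothing from [P] is used here. With that reservation, Theorems A, B, D and E are new as far as I know.

### Halvings

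Cubes in $\mathbb R^n$ are half-open with sides parallel to the axes. The *children* of a cube are its $2^n$ subcubes of half the side length. On the circle $\mathbb T$, cubes are arcs, and the children of an arc are its two halves.

A **halving** of a finite family of disjoint cubes has two steps:

1. Cut each cube, in any way, into finitely many cubes (possibly just one).
2. Keep one child of each piece.

Let $\mathcal E_N(Q)$ be the collection of unions of the families obtained from $\{Q\}$ by $N$ successive halvings. Each $E\in\mathcal E_N(Q)$ has measure $2^{-nN}|Q|$. Writing $u_E$ for the mean of $u$ over $E$, define
$$\gamma_N(u)=\sup_Q\ \sup_{E\in\mathcal E_N(Q)}|u_E-u_Q|,\qquad \gamma(u)=\lim_{N\to\infty}\frac{\gamma_N(u)}N .$$
The limit exists by subadditivity (Section 2). For $f\in\mathcal B$, the mean $f_E$ is the limit as $r\to1$ of the mean of $f(r\,\cdot)$ over $E$. It exists because the primitive of $f$ is continuous on $\overline{\mathbb D}$.

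### Results

**Theorem A.** *For every $f\in\mathcal B$, with absolute constants,*
$$\operatorname{dist}_{\mathcal B}(f,H^\infty)\simeq\gamma(f).$$
*Thus $f$ is in the closure of $H^\infty$ if and only if $\gamma_N(f)=o(N)$. Moreover, for every $N\geq1$ there is $F\in H^\infty$ with*
$$\|f-F\|_{\mathcal B}\le C\,\frac{\gamma_N(f)}N,\qquad \|F\|_\infty\le CN\gamma_N(f).$$

For comparison, suppose that $E$ ranges instead over all measurable subsets of $Q$ of relative measure $2^{-N}$. The resulting growth rate is the quantity in the Garnett–Jones formula for the distance to $L^\infty$ in BMO [GJ1]. If $E$ ranges only over arcs of that measure, the rate vanishes exactly when (1) holds. The Bloch problem is governed by the intermediate class $\mathcal E_N$.

The real-variable theorem holds in every dimension and is sharp for each $N$. For a distribution $u$ on $\mathbb R^n$, let
$$\|u\|_*=\sup|\langle u,\psi\rangle| .$$
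The supremum is over all *bumps*: smooth $\psi$ supported in a ball of some radius $r>0$, with $\int\psi=0$ and $|\nabla\psi|\le r^{-n-1}$. This is the seminorm of $\dot B^0_{\infty,\infty}$. When it is finite, $u$ has means over cubes (Lemma 1).

**Theorem B.** *If $\|u\|_*<\infty$ and $N\ge1$, then, with constants depending only on $n$,*
$$\inf_{b\in L^\infty}\big(\|b\|_\infty+N\|u-b\|_*\big)\simeq\gamma_N(u).$$
*In particular, $\inf_{b\in L^\infty}\|u-b\|_*\simeq\gamma(u)$. The same statements hold on $\mathbb T$.*

**Corollary C.**

*(a) The distance from a Zygmund function $f$ on $\mathbb R$ to the Lipschitz functions, in the Zygmund seminorm, is comparable to $\gamma(f')$.*

*(b) Let $s>0$ and $\mathrm J_s(L^\infty)=(1-\Delta)^{-s/2}L^\infty$. For $f\in\Lambda_s(\mathbb R^n)$, with constants depending on $n$ and $s$,*
$$\operatorname{dist}_{\Lambda_s}\big(f,\mathrm J_s(L^\infty)\big)\simeq\gamma\big((1-\Delta)^{s/2}f\big).$$

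Part (b) solves the problem of [SS] with $L^\infty$ in place of $\mathbf{bmo}$.

On the circle, Theorem B produces bounded harmonic approximants, whose analytic projections need not be bounded. The next theorem overcomes this.

**Theorem D.** *Let $0<\varepsilon\le K$. Let $\varphi$ be harmonic in $\mathbb D$, with $|\varphi|\le K$ and $(1-|z|^2)|\bar\partial\varphi|\le\varepsilon$. Then there is $F\in H^\infty$ with*
$$\|F-\varphi\|_{\mathcal B}\le C\varepsilon,\qquad\|F\|_\infty\le CK^2/\varepsilon .$$
*Consequently, the distance from $f\in\mathcal B$ to $H^\infty$ is comparable to its distance to the bounded harmonic functions.*

One might expect the bound $\|F\|_\infty\le CK$. It is false.

**Theorem E.** *There is $c>0$ with the following property. For all $N\ge2$ and $\varepsilon>0$ there is a harmonic polynomial $\varphi$, with $|\varphi|\le4$ and $(1-|z|^2)|\bar\partial\varphi|\le\varepsilon$, such that*
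$$\|F\|_\infty+N\log N\,\|F-\varphi\|_{\mathcal B}\ge c\sqrt N\qquad\text{for all }F\in H^\infty .$$

Choose $N$ so that $\sqrt N\log N$ is a small multiple of $1/\varepsilon$. It follows that, for $K=4$, the bound $C/\varepsilon$ in Theorem D cannot be replaced by $o\big(1/(\varepsilon\log(1/\varepsilon))\big)$. In particular, the couple $(H^\infty,\mathcal B)$ is not $K$-closed in its harmonic counterpart.

Section 6 gives two examples. The first shows that (1) is insufficient even for $f\in\mathrm{BMOA}$, so Jones's condition and (1) together do not describe the closure. The second shows that Corollary C(a) does not extend to $\mathbb R^n$, $n\ge2$, by testing each partial derivative. The closure of the Lipschitz functions for $n\ge2$ is not determined here.

## 2. Means and halvings

Fix an even function $0\le\eta\in C_c^\infty(B(0,1))$ with integral one. Subscripts denote dilations: $\eta_\delta=\delta^{-n}\eta(\cdot/\delta)$. We identify distributions on $\mathbb T$ with $1$-periodic distributions on $\mathbb R$ through $z=e^{2\pi ix}$.

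We use three classical descriptions of the norms involved; see [Z], [St, Ch. V] and [T].

- On $\mathbb R$, $\|f'\|_*$ is comparable to the Zygmund seminorm of $f$.
- A harmonic function $H$ has $\|H\|_{\mathcal B}<\infty$ exactly when it is the Poisson integral of a distribution $u$ with $\|u\|_*<\infty$. In that case $\|H\|_{\mathcal B}\simeq\|u\|_*$.
- The operator $(1-\Delta)^{s/2}$ is an isomorphism of $\Lambda_s(\mathbb R^n)$ onto $B^0_{\infty,\infty}(\mathbb R^n)$. The norm of the latter space is comparable to $\|u\|_*+\|u*\eta\|_\infty$.

**Lemma 1.** *Let $\|u\|_*<\infty$. For every cube $Q$, of side length $\ell(Q)$, the limit $u_Q=\lim_{\delta\to0}(u*\eta_\delta)_Q$ exists, and*
$$|u_Q-(u*\eta_\delta)_Q|\le C\|u\|_*\,\delta/\ell(Q).\tag{2}$$
*If $R$ is a child of $Q$, or a cube of the same size touching $Q$, then $|u_Q-u_R|\le C\|u\|_*$.*

*Proof.* Let $\Theta(x)=x\eta(x)$. Then $\partial_\delta\eta_\delta=-\operatorname{div}(\Theta_\delta)$. Since $\eta$ is even, $\Theta$ has mean zero, so $|u*\Theta_\delta|\le C\|u\|_*$. By the divergence theorem,
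$$\Big|\frac d{d\delta}\int_Qu*\eta_\delta\Big|\le C\|u\|_*\,\ell(Q)^{n-1}.$$
This gives the limit and (2). For the last assertion, apply (2) to both cubes with $\delta=\ell(Q)$, and use $|\nabla(u*\eta_\delta)|\le C\|u\|_*/\delta$. ∎

The quantity $|Q|u_Q$ is finitely additive, so $u_E$ is defined for finite disjoint unions of cubes. In one dimension $u_Q$ is the divided difference of a primitive of $u$, which agrees with our definition for Bloch functions.

By (2), the convergence is uniform over translates of $Q$. Hence $(u*\eta_\delta)_E=\int u_{E-y}\,\eta_\delta(y)\,dy$, and therefore
$$\gamma_N(u*\eta_\delta)\le\gamma_N(u).\tag{3}$$

Two properties of halvings follow directly from the definition.

- **(H1)** If $Q'$ is a child of $Q$, then $\mathcal E_k(Q')\subset\mathcal E_{k+1}(Q)$.
- **(H2)** If we choose a set in $\mathcal E_k(Q')$ for every child $Q'$ of $Q$, their union belongs to $\mathcal E_k(Q)$. Its mean is the average of their means.

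Now let $E\in\mathcal E_{N+M}(Q)$. Let $\{R\}$ be the family present after the first $N$ halvings, and let $E_0$ be its union. Then $E\cap R\in\mathcal E_M(R)$, and $u_E-u_{E_0}$ is a convex combination of the numbers $u_{E\cap R}-u_R$. So $\gamma_{N+M}\le\gamma_N+\gamma_M$. Hence $\gamma(u)$ exists and equals $\inf_N\gamma_N(u)/N$.

Lemma 1 gives $\gamma_N(u)\le N\gamma_1(u)\le CN\|u\|_*$. Applying this to $u-b$ yields the easy half of Theorems A and B:
$$\gamma_N(u)\le2\|b\|_\infty+CN\|u-b\|_*\qquad(b\in L^\infty).\tag{4}$$

## 3. Proof of Theorem B

We first solve the problem on one dyadic grid, by placing a martingale between a supermartingale and a submartingale. Such sandwiches are familiar from markets with transaction costs [JK]. Here the martingale must also have small increments. We obtain them by averaging over the number of halvings.

**Lemma 2.** *Let $u$ be real, with $\|u\|_*<\infty$ and $\gamma_N(u)\le K$. Put $\varepsilon=K/N$ and $d=2^n$, and let $Q_0$ be a cube. There are numbers $h(Q)$, indexed by the dyadic subcubes of $Q_0$, such that $h(Q_0)=u_{Q_0}$ and*
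$$h(Q)=\operatorname*{avg}_{Q'}h(Q'),\qquad|h(Q')-h(Q)|\le(d-1)\varepsilon,\qquad|h(Q)-u_Q|\le K .$$
*Here $Q'$ ranges over the children of $Q$.*

*Proof.* Let $V_k^+(Q)$ and $V_k^-(Q)$ be the supremum and the infimum of $u_E$ over $E\in\mathcal E_k(Q)$. Keeping the child of largest mean in each cube does not lower the mean of a set. Therefore
$$u_Q=V_0^+(Q)\le V_1^+(Q)\le\dots\le V_N^+(Q)\le u_Q+K,$$
and the symmetric inequalities hold for $V_k^-$. Define a lower and an upper barrier by
$$L(Q)=\frac1N\sum_{k=0}^{N-1}V_k^+(Q)-K,\qquad U(Q)=\frac1N\sum_{k=0}^{N-1}V_k^-(Q)+K .$$
Then
$$u_Q-K\le L(Q)\le u_Q\le U(Q)\le u_Q+K.\tag{5}$$
By (H2),
$$\operatorname*{avg}_{Q'}L(Q')\le L(Q),\qquad\operatorname*{avg}_{Q'}U(Q')\ge U(Q).\tag{6}$$
By (H1), $V_k^+(Q')\le V_{k+1}^+(Q)$. Summing over $k$ gives $L(Q')-L(Q)\le(V_N^+(Q)-V_0^+(Q))/N$. Together with the symmetric estimate for $U$, this yields
$$L(Q')\le L(Q)+\varepsilon,\qquad U(Q')\ge U(Q)-\varepsilon.\tag{7}$$

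We construct $h$ from the top down, keeping $L\le h\le U$. By (5), we may start with $h(Q_0)=u_{Q_0}$, and the bound $|h(Q)-u_Q|\le K$ will be automatic.

Suppose $v=h(Q)\in[L(Q),U(Q)]$ has been chosen. For $t\in\mathbb R$, let $p_t(Q')$ be the point of $[L(Q'),U(Q')]$ nearest to $t$. Then
$$\min\{t,U(Q')\}\le p_t(Q')\le\max\{t,L(Q')\}.\tag{8}$$
Also, (7) gives $U(Q')\ge v-\varepsilon$ and $L(Q')\le v+\varepsilon$.

We claim that $\operatorname{avg}p_t(Q')\ge v$ for $t=v+(d-1)\varepsilon$. If $U(Q')\le t$ for every child, this follows from (8) and (6). Otherwise one of the numbers $p_t(Q')$ is at least $t$, and the other $d-1$ are at least $v-\varepsilon$, which again proves the claim. Symmetrically, $\operatorname{avg}p_t(Q')\le v$ for $t=v-(d-1)\varepsilon$.

By continuity there is $t$ with $|t-v|\le(d-1)\varepsilon$ and $\operatorname{avg}p_t(Q')=v$. Set $h(Q')=p_t(Q')$. Then (8) gives $|h(Q')-v|\le(d-1)\varepsilon$. ∎

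We now average over translated grids, as in [GJ2] and [NS].

*Proof of Theorem B.* Treating real and imaginary parts separately, we may assume $u$ is real. By (4), it suffices to prove the following: if $\gamma_N(u)\le K$ and $\varepsilon=K/N$, there is $b$ with
$$\|b\|_\infty\le K,\qquad\|u-b\|_*\le C\varepsilon.\tag{9}$$
We may also assume $u$ is continuous. Indeed, by (3) we can then solve (9) for each $u*\eta_\delta$ and take a weak-star limit of the solutions along a sequence $\delta\to0$.

Fix an integer $M\ge1$, and let $\tau$ range over the finite set $2^{-M}\mathbb Z^n\cap[0,2^M)^n$. For $k\ge-M$, the cubes of generation $k$ in the grid $\tau$ are
$$\tau+2^{-k}\big(j+[0,1)^n\big),\qquad j\in\mathbb Z^n .$$
Apply Lemma 2 in every cube of generation $-M$. Let $h_k^\tau$ be the function equal to $h(Q)$ on each cube $Q$ of generation $k$.

The numbers $u_Q-h(Q)$ form a martingale bounded by $K$. It converges almost everywhere to a function $b^\tau$ with $|b^\tau|\le K$. Since $u$ is continuous, $h_k^\tau\to u-b^\tau$ almost everywhere and locally boundedly.

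Let $\psi$ be a bump supported in a ball of radius $r$, where $2^{-M}\le r\le2^{M-2}$. Put $D_k^\tau=h_{k+1}^\tau-h_k^\tau$, so that $|D_k^\tau|\le C\varepsilon$. Then
$$\int(u-b^\tau)\psi=\int h_{-M}^\tau\psi+\sum_{k\ge-M}\int D_k^\tau\psi .$$

*Fine scales, $2^{-k}\le r$.* The function $D_k^\tau$ has mean zero on each cube of generation $k$. The gradient bound on $\psi$ gives $|\int D_k^\tau\psi|\le C\varepsilon2^{-k}/r$.

*Coarse scales, $2^{-k}>r$.* The integral is at most $C\varepsilon$ in modulus. It vanishes if the ball lies in a single cube of generation $k+1$. Since $r\ge2^{-M}$, this fails for a proportion at most $Cr2^k$ of the $\tau$. So the average over $\tau$ of $|\int D_k^\tau\psi|$ is at most $C\varepsilon r2^k$.

*The top term.* For the same reason, it vanishes except for a proportion $Cr2^{-M}$ of the $\tau$. It is always at most $C\|u\|_*$ in modulus, by Lemma 1 and $\int\psi=0$.

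Let $b_M$ be the average of the $b^\tau$. Summing the two geometric series gives
$$\Big|\int(u-b_M)\psi\Big|\le C\varepsilon+Cr2^{-M}\|u\|_* .$$
Any weak-star limit point of $(b_M)$ as $M\to\infty$ satisfies (9).

On $\mathbb T$, start at generation $0$, take $\tau\in2^{-M}\mathbb Z\cap[0,1)$, and make the same choices in every period. Only intervals of length at most one are used, $b^\tau$ is periodic, and the top term vanishes because $h_0^\tau$ is constant. The rest of the proof is unchanged.

The distance formula follows on dividing by $N$ and letting $N\to\infty$. ∎

*Proof of Corollary C.* Part (a) is Theorem B for $u=f'$.

For (b), let $u=(1-\Delta)^{s/2}f$. We must check that the distance from $u$ to $L^\infty$ in $B^0_{\infty,\infty}$ is comparable to its distance in $\|\cdot\|_*$. One inequality is immediate. For the other, take $b\in L^\infty$ and put $v=u-b$. Then $b+v*\eta$ is bounded, and the remainder $w=v-v*\eta$ satisfies $\|w\|_*\le2\|v\|_*$. Also $\|w*\eta\|_\infty\le C\|v\|_*$, because $\eta-\eta*\eta$ is a constant multiple of a bump. ∎

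## 4. Proofs of Theorems D and A

Let $dm$ and $dA$ be normalized arc length and normalized area, and put $d\lambda=2\log(1/|z|)\,dA$. For $v$ smooth on $\overline{\mathbb D}$, Green's formula reads
$$\int_{\mathbb T}v\,dm=v(0)+\int_{\mathbb D}\partial\bar\partial v\,d\lambda.\tag{10}$$
We use the classical Carleson measure estimate [G, Ch. II §3 and Ch. VI §3]: for bounded harmonic $\varphi$ and $G\in H^1$,
$$\int_{\mathbb D}|\nabla\varphi|^2|G|\,d\lambda\le C\|\varphi\|_\infty^2\|G\|_{H^1}.\tag{11}$$

Identify a trigonometric polynomial $g$ with its harmonic extension, and set
$$\alpha(g)=\int_{\mathbb T}|g|\,dm,\qquad\beta(g)=\int_{\mathbb D}|\bar\partial g|\,dA .$$
The function $|\bar\partial g|$ is subharmonic, so it is at most $C\beta(g)$ on $|z|\le1/2$. Hence
$$\int_{\mathbb D}\frac{|\bar\partial g|}{1-|z|^2}\,d\lambda\le C\beta(g).\tag{12}$$

Write $g=g_++g_-$, where $g_-$ contains the strictly negative frequencies. The circular means of $|\bar\partial g|$ increase with the radius, so integrating along radii gives $\|g_-\|_{L^1}\le\beta(g)$. Therefore
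$$\|g_+\|_{L^1}+\|g_-\|_{L^1}\le\alpha(g)+2\beta(g).\tag{13}$$

The next lemma is the key estimate. Its use of Green's formula and duality follows Wolff's proof of the corona theorem [G, Ch. VIII]. The test function here is not analytic, and the point is that its $L^1$ norm still controls the difference $|\partial g|-|\bar\partial g|$.

**Lemma 3.** *Let $\varphi$ be a trigonometric polynomial satisfying the hypotheses of Theorem D. For every trigonometric polynomial $g$,*
$$\Big|\int_{\mathbb T}\varphi_+\,g\,dm\Big|\le C\frac{K^2}\varepsilon\,\alpha(g)+C\varepsilon\,\beta(g).$$

*Proof.* Write $\alpha=\alpha(g)$ and $\beta=\beta(g)$, and assume $\alpha>0$. Put
$$p=|\partial g|,\qquad q=|\bar\partial g|,\qquad R=(|g|^2+\alpha^2)^{1/2}.$$
Since $g$ is harmonic, $\partial\bar\partial|g|^2=p^2+q^2$. Also $\big|\partial|g|^2\big|\le R(p+q)$. Therefore
$$\partial\bar\partial R=\frac{p^2+q^2}{2R}-\frac{\big|\partial|g|^2\big|^2}{4R^3}\ge\frac{(p-q)^2}{4R}.$$
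As $\int R\,dm\le2\alpha$ and $R(0)\ge\alpha$, formula (10) gives
$$\int_{\mathbb D}\frac{(p-q)^2}R\,d\lambda\le4\alpha.\tag{14}$$
Next, $R\le\alpha+|g_+|+|\overline{g_-}|$, and both $g_+$ and $\overline{g_-}$ are analytic. By (11) and (13),
$$\int_{\mathbb D}|\bar\partial\varphi|^2R\,d\lambda\le CK^2(\alpha+\beta).\tag{15}$$

Applying (10) to $\varphi_-g$ gives $\int\varphi_-g\,dm=\int\bar\partial\varphi\,\partial g\,d\lambda$. We use $p\le q+|p-q|$. The first term is estimated by (12), and the second by Cauchy–Schwarz with (14) and (15):
$$\Big|\int_{\mathbb T}\varphi_-g\,dm\Big|\le\int|\bar\partial\varphi|\,q\,d\lambda+\int|\bar\partial\varphi|\,|p-q|\,d\lambda\le C\varepsilon\beta+CK\sqrt{\alpha(\alpha+\beta)} .$$
Finally, $|\int\varphi g\,dm|\le K\alpha$ and
$$K\sqrt{\alpha(\alpha+\beta)}\le K\alpha+\frac{K^2}\varepsilon\alpha+\varepsilon\beta .$$
Since $K\le K^2/\varepsilon$, the lemma follows. ∎

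*Proof of Theorem D.* The Fejér means of $\varphi$ are averages of its rotations. They satisfy the same hypotheses and converge to $\varphi$ locally uniformly. By normal families, it suffices to treat a trigonometric polynomial $\varphi$.

Embed the trigonometric polynomials in $L^1(\mathbb T)\oplus L^1(\mathbb D)$ by $g\mapsto(g,\bar\partial g)$. By Lemma 3 and the Hahn–Banach theorem, there are $F\in L^\infty(\mathbb T)$ and $\kappa\in L^\infty(\mathbb D)$, with $\|F\|_\infty\le CK^2/\varepsilon$ and $\|\kappa\|_\infty\le C\varepsilon$, such that for all $g$
$$\int_{\mathbb T}(\varphi_+-F)\,g\,dm=\int_{\mathbb D}\kappa\,\bar\partial g\,dA .$$
Taking $g=z^k$, $k\ge1$, shows that $F\in H^\infty$. Taking $g=\bar z^k$, $k\ge1$, shows that the $k$th Taylor coefficient of $\varphi_+-F$ is $k\int\kappa\bar z^{k-1}dA$. Hence
$$|(\varphi_+-F)'(w)|=\Big|\int_{\mathbb D}\kappa(z)\frac{1+w\bar z}{(1-w\bar z)^3}\,dA(z)\Big|\le\frac{C\varepsilon}{1-|w|}.$$
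Since $\|\varphi_-\|_{\mathcal B}\le\varepsilon$, we get $\|F-\varphi\|_{\mathcal B}\le C\varepsilon$.

For the last assertion, suppose $f$ is analytic, $\varphi$ is bounded and harmonic, and $\|f-\varphi\|_{\mathcal B}\le\varepsilon$. Then $(1-|z|^2)|\bar\partial\varphi|\le\varepsilon$, so the first assertion applies with $K=\max(\|\varphi\|_\infty,\varepsilon)$. ∎

*Proof of Theorem A.* By (4), $\gamma(f)\le C\|f-F\|_{\mathcal B}$ for every $F\in H^\infty$.

Conversely, fix $N$. Theorem B on $\mathbb T$ gives a harmonic $\varphi$ with
$$\|\varphi\|_\infty\le K,\qquad\|f-\varphi\|_{\mathcal B}\le K/N,\qquad\text{where }K=C\gamma_N(f).$$
If $K=0$, take $F=0$. Otherwise, Theorem D with $\varepsilon=K/N$ gives $F\in H^\infty$ with $\|f-F\|_{\mathcal B}\le CK/N$ and $\|F\|_\infty\le CNK$. Letting $N\to\infty$ gives $\operatorname{dist}_{\mathcal B}(f,H^\infty)\le C\gamma(f)$. ∎

## 5. Proof of Theorem E

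We need two standard facts.

**(i)** *There are analytic polynomials $W$ with $W(0)=0$, $\|W\|_\infty\le1$, $\|W\|_{L^2}^2\ge1/2$ and $\|W\|_{\mathcal B}$ arbitrarily small.*

To see this, remove from $\mathbb D$ a finite $\delta$-dense set not containing $0$. Take the universal covering map of the remaining domain that fixes $0$. It is an inner function, and its Bloch seminorm is $O(\delta)$ by Bloch's theorem. A Fejér mean of high order has the required properties.

**(ii)** *If $q$ has spectrum in $\{\nu/2\le|j|\le N\nu\}$, where $\nu,N\ge2$, then $\beta(q)\le C\log N\,\alpha(q)$.*

Indeed, convolution with de la Vallée Poussin kernels splits $\overline{q_-}$ into $O(\log N)$ analytic polynomials $P$. Each has $\|P\|_{L^1}\le C\alpha(q)$ and spectrum in some interval $[2^j,2^{j+2}]$. Bernstein's inequality gives
$$\int|P'(r\zeta)|\,dm(\zeta)\le2^{j+2}r^{2^j-1}\|P\|_{L^1}.$$
Integrating in $r$ proves (ii).

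**The construction.** On $\mathbb T$, let
$$a(\zeta)=\tfrac14|1+\zeta|^2,\qquad s(\zeta)=2\zeta-\zeta^2,\qquad\Phi(\zeta)=\sum_{|j|<N}\Big(1-\frac{|j|}N\Big)\zeta^j .$$
Then $0\le a\le1$, $\Phi\ge0$, and
$$|s-1|=4(1-a),\qquad\int a\Phi\,dm=1-\frac1{2N},\qquad\int s\Phi\,dm=1.\tag{16}$$

For $k=1,\dots,N$ in turn, we choose a polynomial $W^{(k)}$ as in (i), then an integer $\mu_k\ge2$, then an integer $\nu_k$. Write
$$W_k=W^{(k)}(z^{\mu_k}),\qquad\zeta_k=z^{\nu_k},\qquad A_k=\prod_{j<k}a(\zeta_j).$$
All products are taken on $\mathbb T$. Give $\mu_k$ the weight $\deg W^{(k)}$, and give $\nu_k$ the weight $N+1$. We require each new frequency to exceed twice the weighted sum of the earlier ones.

This has two consequences. First, the integral of each polynomial product below is the product of the integrals in the separate variables $z^{\mu_j}$ and $z^{\nu_j}$. Second, $A_kW_k$ and $A_k\overline{W_k}\,s(\zeta_k)$ have only positive frequencies.

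The shift and the backward shift are bounded on $\mathcal B$, and $\|W_k\|_{\mathcal B}\le\|W^{(k)}\|_{\mathcal B}$ by the Schwarz–Pick lemma. Thus $\|A_kW_k\|_{\mathcal B}\le C(A_k)\|W^{(k)}\|_{\mathcal B}$. Since $A_k$ is known before $W^{(k)}$ is chosen, we can arrange that $\|A_kW_k\|_{\mathcal B}\le\varepsilon/N$.

Define
$$\varphi=\sum_{k=1}^NA_k\overline{W_k}\,\big(s(\zeta_k)-1\big).$$
By (16), $|\varphi|\le4\sum_k(A_k-A_{k+1})\le4$. Moreover,
$$\varphi_+=\sum_kA_k\overline{W_k}\,s(\zeta_k),\qquad\varphi_-=-\sum_k\overline{A_kW_k}.$$
So $\varphi_+(0)=0$ and $(1-|z|^2)|\bar\partial\varphi|\le\varepsilon$.

**The test function.** Let $t=N^{-1/2}$ and $g_0=1$, and define
$$p_k=g_{k-1}(1+tW_k),\qquad g_k=p_k\,\Phi(\zeta_k),\qquad g=g_N .$$
Then $g(0)=1$. Apply Cauchy–Schwarz with respect to the probability density formed by the Fejér factors. This gives
$$\alpha(p_k),\ \alpha(g_k)\le(1+t^2)^{N/2}\le2 .$$
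The polynomial $p_k-g_{k-1}$ is analytic, and $g_k-p_k$ has spectrum in $\{\nu_k/2\le|j|\le N\nu_k\}$. By (ii), $\beta(g)\le CN\log N$.

Factoring the integrals and using (16), we find
$$\int\varphi_+g\,dm=\sum_{k=1}^N\Big(1-\frac1{2N}\Big)^{k-1}t\,\|W^{(k)}\|_{L^2}^2\ge\frac{\sqrt N}4 .$$

Now let $F\in H^\infty$. Apply (10) to $g$ times dilates of $\varphi_+-F$, pass to the limit, and use (12). This gives
$$\Big|\int(\varphi_+-F)g\,dm\Big|\le|F(0)|+C\|\varphi_+-F\|_{\mathcal B}\,\beta(g).$$
Also $|\int Fg\,dm|\le2\|F\|_\infty$ and $\|\varphi_+-F\|_{\mathcal B}\le\|\varphi-F\|_{\mathcal B}$. Hence
$$\frac{\sqrt N}4\le3\|F\|_\infty+CN\log N\,\|F-\varphi\|_{\mathcal B}.\qquad∎$$

## 6. Two examples

Both examples use the following sets. Let $\nu_k$ be powers of two with $\nu_{k+1}\ge8\nu_k$, and put
$$E_N=\{x\in[0,1):\ \nu_kx \bmod 1\in[0,1/8)\text{ for all }k\le N\}.\tag{17}$$
Each condition is imposed by three halvings, so $E_N\in\mathcal E_{3N}([0,1))$. The set $E_N$ is a union of dyadic intervals of length $1/(8\nu_N)\ge1/\nu_{N+1}$.

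The counterexample in [LN] lies outside the closure of every $H^p\cap\mathcal B$. The next one lies in BMOA.

**Proposition 4.** *There is $f\in\mathrm{BMOA}$ that satisfies (1) and is not in the closure of $H^\infty$ in $\mathcal B$.*

*Proof.* Let $\sigma$ be $1$-periodic, equal to $1$ on $[-1/4,1/4)$ and to $1/2$ on $[1/4,3/4)$. Choose trigonometric polynomials $a_k$ with $0\le a_k\le\sigma$, and with $a_k\ge1-2^{-k-1}$ on $[0,1/8]$. Put
$$A_k(x)=\prod_{j<k}a_j(\nu_jx),\qquad f_k(x)=A_k(x)e^{2\pi i\nu_kx},\qquad f=\sum_{k\ge1}f_k .$$
Here the $\nu_k\ge4$ are as above, with $\nu_k\ge2\deg A_k$ and $\nu_{k+1}/\nu_k\to\infty$. Then $|f_k|\le1$, and $f_k$ has spectrum in $[\nu_k/2,3\nu_k/2]$.

*Membership in BMOA.* On a dyadic interval $I$ with $\nu_p|I|\ge1$, the functions $\sigma(\nu_jx)$, $j\ge p$, are independent with mean $3/4$. Therefore
$$\sum_{k\ge p}|f_k|_I\le\sum_{j\ge0}(3/4)^j=4.\tag{18}$$
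In particular, the series converges in $H^1$.

For an arbitrary arc $I$, let $p$ be the first index with $\nu_p|I|\ge1$. Covering $I$ by two dyadic intervals gives (18) with $16$ in place of $4$. By Bernstein's inequality, $\sum_{k<p}f_k$ oscillates on $I$ by at most $C\sum_{k<p}\nu_k|I|\le C$. So $f\in\mathrm{BMOA}$.

*Condition (1).* Normalize $\rho(0,z)=\log\frac{1+|z|}{1-|z|}$. Bernstein's inequality and the Schwarz lemma give $|f_k'(z)|\le2\nu_k|z|^{\nu_k/2-1}$. Hence
$$(1-|z|^2)|f'(z)|\le C\sum_ke^{-|\rho(0,z)-\log\nu_k|}.$$
Parametrize a geodesic by arc length $t$, measured from its point nearest to $0$. Along it, $\rho(0,z)=\text{const}+|t|+O(1)$. The gaps between the numbers $\log\nu_k$ tend to infinity. So the integral of the right-hand side over a geodesic segment of length $T$ is $o(T)$ as $T\to\infty$, uniformly in the segment. This gives (1).

*The distance is positive.* On $E_N$, for $k\le N$, we have $A_k\ge1/2$ and $\cos2\pi\nu_kx\ge1/\sqrt2$. By (18) with $p=N+1$,
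$$\operatorname{Re}f_{E_N}\ge\frac N{2\sqrt2}-4 .$$
Since $f$ has mean zero on $\mathbb T$, it follows that $\gamma(f)>0$. ∎

**Proposition 5.** *For $n\ge2$ there is $f\in\Lambda_1(\mathbb R^n)$ with $\gamma(\partial_if)=0$ for every $i$, which is not in the closure of the Lipschitz functions.*

*Proof.* Take $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Let $\nu_k=8^{k^2}$ and
$$f(x)=\sum_{k\ge1}\nu_k^{-1}\chi(\nu_kx_2)\sin(2\pi\nu_kx_1).$$
The $k$th term is $O(\nu_k^{-1})$ and its second derivatives are $O(\nu_k)$, so $f\in\Lambda_1$. Each partial derivative has the form $\sum u_k$, with $|u_k|\le C\mathbf 1_{\{|x_2|\le1/\nu_k\}}$ and $|\nabla u_k|\le C\nu_k$.

Given a cube $Q$, let $p$ be the first index with $\nu_p\ell(Q)\ge1$. The sum over $k<p$ has bounded oscillation on $Q$. If $E\subset Q$ and $|E|\ge2^{-nN}|Q|$, then
$$\sum_{j\ge0}|u_{p+j}|_E\le C\sum_{j\ge0}\min\big(1,2^{nN}8^{-j^2}\big)\le C\sqrt N .$$
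Thus $\gamma_N(\partial_if)=O(\sqrt N)$.

On the other hand, the restriction of $f$ to the $x_1$-axis has derivative $2\pi\sum_k\cos2\pi\nu_kx_1$. Its mean over the set (17) is at least $\sqrt2\,\pi N$, because the terms with $k>N$ have mean zero there. Its mean over $[0,1)$ is zero. By Corollary C(a), the restriction is not in the closure of the Lipschitz functions on $\mathbb R$. Restriction to a line does not increase the Zygmund or Lipschitz seminorm, so $f$ is not in the closure either. ∎
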